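\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{singtheorem}{Singularity Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Coplanar CMC surfaces of arbitrary topology]
{Coplanar constant mean curvature surfaces\\ of arbitrary topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gro{\ss}e-Brauckmann, Kusner and Sullivan classified the coplanar constant mean curvature surfaces of genus zero with finitely many ends by spherical metrics. We extend their classification to Alexandrov-symmetric surfaces of bounded curvature with any genus and any number of ends, finite or infinite. In genus zero every admissible metric occurs; in positive genus a metric occurs exactly when an associated holonomy is trivial. As an application we find degenerate Alexandrov-embedded surfaces with Delaunay ends, and moduli spaces of such surfaces which are not topological manifolds.
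\end{abstract}
\maketitle

\section*{Introduction}

Gluing constructions, starting with those of Kapouleas~\cite{kap}, show that complete embedded surfaces of nonzero constant mean curvature exist in great variety. Much less is known about the totality of such surfaces. The largest family classified so far consists of the surfaces of genus zero with finitely many coplanar ends. Here we remove both topological restrictions from that classification.

We write CMC for mean curvature~$1$ with respect to a unit normal~$\nu$. A \emph{$k$-unduloid} is a properly immersed CMC surface of finite genus with $k$ embedded ends which is \emph{Alexandrov-embedded}, meaning that it bounds a properly immersed three-manifold on the side of~$\nu$. It is \emph{coplanar} if it lies in a half-space. Let $\M_{g,k}$ be the space of $k$-unduloids of genus~$g$ with labelled ends, modulo orientation-preserving motions. Its topology is that of smooth convergence on compact subsets of the underlying punctured surface. Let $\M'_{g,k}$ be the subspace of coplanar surfaces.

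Korevaar, Kusner and Solomon~\cite{kks} proved that each end of a $k$-unduloid is asymptotic to a Delaunay unduloid, of some \emph{necksize} $n\in(0,\pi]$. They also proved that a coplanar $k$-unduloid has a mirror plane which cuts it into two connected graphs over an immersed planar region. Gro{\ss}e-Brauckmann, Kusner and Sullivan~\cite{gks1,gks2} put a spherical metric on such a graph. They showed that the resulting \emph{classifying map}~$\Phi$ is a homeomorphism from the cyclically labelled part of $\M'_{0,k}$ onto a connected $(2k-3)$-manifold of metrics on the disk. With Korevaar and Ratzkin~\cite{gkkrs} they then showed that these surfaces are \emph{nondegenerate}: they have no nonzero $L^2$ Jacobi fields. That paper notes that no classification is available in higher genus and suggests that its methods might extend there. It also asks whether every $k$-unduloid is nondegenerate, which by~\cite{kmp} would make every $\M_{g,k}$ a manifold.

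To state our results, let $z$ be the height in~$\R^3$, let $\bk$ be the vertical unit vector, and let $P=\{z=0\}$. Let $G$ be the group of orientation-preserving motions of~$P$, acting on $\R^3$ and preserving~$z$. On a CMC surface put $a:=-\langle\nu,\bk\rangle$.

\begin{definition}
A \emph{half} is a connected orientable surface~$N$ with nonempty boundary, together with a CMC immersion~$f$ of its universal cover which is equivariant under a \emph{holonomy} homomorphism $\pi_1N\to G$. We require that $z>0$ and $a>0$ in the interior, that $z=a=0$ on~$\partial N$, that the induced metric $ds^2$ be complete, and that the second fundamental form~$A$ be bounded.
\end{definition}

If the holonomy is trivial, reflection in~$P$ doubles $N$ to a complete immersed surface in~$\R^3$. These doubles are the \emph{Alexandrov-symmetric} CMC surfaces of bounded curvature. They include all coplanar $k$-unduloids.

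\begin{definition}
A \emph{cone metric} is a connected orientable surface $(D,h)$, locally isometric to the unit sphere~$\Sp^2$, with the following property. The set $V$ of \emph{vertices}, the points added to $D$ by completion, is nonempty; and for some $\eps>0$ the punctured $\eps$-balls about the vertices are disjoint cones
$$dr^2+\sin^2\! r\,d\vartheta^2,\qquad 0<r<\eps,\quad \vartheta\in\R/\theta\Z,$$
of arbitrary angles $\theta\in(0,\infty]$. We then call $D$ \emph{$\eps$-separated}.
\end{definition}

The classifying map assigns to a half its interior, with the metric
\begin{equation}\label{eq:h}
h:=4\big(ds^2-(dz\circ J)^2\big),
\end{equation}
where $J$ is rotation by $\pi/2$ in the tangent plane. We invert it by solving the \emph{height equation} on $(D,h)$:
\begin{equation}\label{eq:height}
\dv\frac{\grad u}{a}=-1,\qquad a=\sqrt{1-|du|^2}>0 .
\end{equation}
With $d:=\dist(\cdot,V)$, call a solution \emph{tame} if $0<u\le d$ and $u\le 2a$.

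\begin{maintheorem}
The map $\Phi$ is a bijection from congruence classes of halves onto isometry classes of cone metrics. Every cone metric~$D$ carries exactly one tame solution~$u$, and the interior of $\Phi^{-1}(D)$ is the graph of $u/2$ over the flat metric
$$h_0=\frac{h-du^2}{4a^2}-\frac{du^2}{4}.$$
Let $\rho_D\colon\pi_1D\to G$ be the holonomy of~$h_0$.
\begin{enumerate}
\item[(i)] The Alexandrov-symmetric CMC surfaces of bounded curvature, of arbitrary topology, correspond bijectively to the cone metrics with $\rho_D=1$.
\item[(ii)] Those of genus zero, with finitely or infinitely many ends, correspond bijectively to all cone metrics on the open disk.
\item[(iii)] For all $g\ge0$ and $k\ge3$, the map $\Phi$ is a homeomorphism from $\M'_{g,k}$ onto $\{D\in\D_{g,k}:\rho_D=1\}$. The necksizes are the slit lengths of the $k$ rays of~$D$.
\end{enumerate}
\end{maintheorem}

Here $\D_{g,k}$, defined in Section~\ref{se:finite}, consists of the metrics of Euler characteristic $1-g$ made of a compact core and $k$ rays of slit spheres. The condition $\rho_D=1$ amounts to $3g$ real equations, and for $g=0$ we recover the homeomorphism of~\cite{gks2}.

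One would like to add, as in genus zero, that the moduli space is a manifold and that its surfaces are nondegenerate. Both statements are false.

\begin{singtheorem}
For each $k\ge4$ there is a degenerate coplanar $k$-unduloid~$M$ of genus $k+1$. If $k$ is a prime power, then neither $\M'_{k+1,k}$ nor $\M_{k+1,k}$ is a topological manifold near~$M$.
\end{singtheorem}

This answers the question of~\cite{gkkrs}. We know of no earlier degenerate Alexandrov-embedded example apart from the sphere. We do not claim that our examples are embedded. Nor do we classify noncoplanar surfaces, or solve the equations $\rho_D=1$ in general.

The map $\Phi$ and the slit spheres are taken from \cite{gks1,gks2}. Equation~\eqref{eq:height} describes spacelike CMC graphs in a Lorentzian product; it is dual to the minimal graph equation in $\Sp^3$ in the sense of Calabi, as generalized by Lee and Manzano~\cite{lm}. For minimal surfaces, coplanar $k$-noids were classified by Cos\'{\i}n and Ros~\cite{cr}. Conjugate graphs were used in genus one by Mazet~\cite{maz}, and for infinitely many ends by Mazet, Rodr\'{\i}guez and Traizet~\cite{mrt}. Our singular examples are modelled on balanced networks, as in~\cite{kap} and in Ratzkin's end-to-end gluing~\cite{rat}. In genus zero, Kusner has announced in lectures that the moduli space of~\cite{gks2} is $\R^{2k-3}$; we neither use nor reprove this.

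Section~\ref{se:class} shows that $\Phi$ takes halves to cone metrics. Section~\ref{se:height} solves the height equation. In Section~\ref{se:inverse} we show that each vertex opens up into a smooth boundary curve, which inverts~$\Phi$. Section~\ref{se:finite} treats finite topology, and Section~\ref{se:sing} proves the Singularity Theorem.

\section{The classifying map}\label{se:class}

\subsection{Height estimates}

On any CMC surface,
\begin{equation}\label{eq:id}
\begin{gathered}
|\nabla z|^2=1-a^2,\qquad \nabla a=A\nabla z,\qquad \nabla^2z=-aA,\\
\Delta z=-2a,\qquad \Delta a=-|A|^2a .
\end{gathered}
\end{equation}
If $|A|$ is bounded, the surface is locally a graph of uniform size with all derivatives bounded. Pointed sequences with a common bound therefore subconverge. For halves this holds up to the boundary, by reflection. Statements about $f$ refer to the universal cover when necessary.

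Where $a>0$, the last identity shows that the surface is stable. We use the curvature estimate of Rosenberg, Souam and Toubiana~\cite{rst}: on a two-sided stable immersed CMC surface in~$\R^3$,
\begin{equation}\label{eq:stable}
|A|(x)\le C/\dist(x,\partial),
\end{equation}
with a universal constant and intrinsic distance to the boundary. As $|A|^2\ge2$, all points of a half lie within a universal distance of its boundary.

The first part of the next lemma is a noncompact version of Serrin's height estimate~\cite{ser}.

\begin{lemma}\label{le:za}
On a half, $z\le a$. At distance at least $\delta>0$ from the boundary, $z$ has a positive lower bound depending only on $\delta$ and $\sup|A|$.
\end{lemma}

\begin{proof}
The function $z-a$ is bounded and vanishes on~$\partial N$. It is subharmonic, since $\Delta(z-a)=(|A|^2-2)a$. Suppose its supremum $\mu$ is positive. Take a maximizing sequence, join its points to $\partial N$ by shortest geodesics, and pass to a limit of neighborhoods of these geodesics. In the limit, $z-a$ has an interior maximum. It thus equals $\mu$ along the whole geodesic, although it vanishes at the endpoint.

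If the second claim failed, we would obtain a limit CMC disk on which $z\ge0$ is superharmonic and vanishes at the center. This disk would be flat, which is absurd.
\end{proof}

\subsection{The spherical metric}

View $\Sp^3$ as the unit quaternions and $\R^3$ as the imaginary ones. By \cite[Thm.~1.1]{gks1}, on a simply connected domain the equation
\begin{equation}\label{eq:cousin}
d\tilde f=\tilde f\,df\circ J
\end{equation}
associates to each CMC immersion~$f$ an isometric minimal immersion $\tilde f$ into~$\Sp^3$, its \emph{cousin}, and conversely. Let $\Pi(q)=q\bk\bar q$ be the Hopf projection, and let $\sigma=\langle q^{-1}dq,\bk\rangle$. The metric of $\Sp^3$ is $\frac14\Pi^*g_{\Sp^2}+\sigma^2$, and $d\sigma$ is $\pm\frac12$ times the pullback of the area form of~$\Sp^2$. Since $\tilde f^*\sigma=dz\circ J$, the metric~\eqref{eq:h} is the pullback of $g_{\Sp^2}$ by $\phi:=\Pi\circ\tilde f$.

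Take a $ds^2$-orthonormal coframe $e^1,e^2$ with $dz$ a multiple of~$e^1$. Then $h=4(e^1)^2+4a^2(e^2)^2$. So $h$ is spherical where $a>0$, with developing map~$\phi$. For $u=2z$ we read off
\begin{equation}\label{eq:dual}
|du|_h^2=1-a^2,\qquad ds^2=\frac{h-du^2}{4a^2},\qquad
\frac{*_h\,du}{a}=2*_{ds^2}dz .
\end{equation}
The area form of $h$ is $4a$ times that of~$ds^2$. Thus $\Delta z=-2a$ is equivalent to the height equation~\eqref{eq:height}.

\begin{proposition}\label{pr:forward}
If $N$ is a half, then $\Phi(N)$ is a cone metric with one vertex for each boundary curve, and $2z$ is a tame solution. The separation constant depends only on $\sup|A|$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:za} and the bound on $\nabla a$, there is $\eta>0$ such that $a\le\frac12$ on $\{z\le\eta\}$. The gradient flow of $z$ identifies this set with $\partial N\times[0,\eta]$. We obtain coordinates $(s,z)$, with $s$ arclength on~$\partial N$, in which
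$$h=\frac{4\,dz^2}{1-a^2}+4a^2b^2\,ds^2_{\partial N},\qquad b(s,0)=1 .$$
All derivatives of $b$, $a$ and $\phi$ are uniformly bounded. Since $z\le a$, we have $a_z\ge1$ at $z=0$.

Consider the universal cover of one component of this collar. There $\phi$ maps the boundary to a point~$q$. Write $\exp_q^{-1}\phi=z\,\xi(s,z)$, where $\xi$ is smooth with bounded derivatives. At $z=0$ the formula for $h$ gives $|\xi|=2$ and $|\xi_s|=2a_z$. Hence the polar coordinates $r=z|\xi|$ and $\vartheta=\arg\xi$ are smooth up to the boundary, where
$$r_z=2,\qquad r_s=0,\qquad |\vartheta_s|=a_z\ge1 .$$
For a uniform $\eps>0$ we may therefore use $(s,r)$ as coordinates on $\{r<\eps\}$, with $|\vartheta_s|\ge\frac12$. So $(r,\vartheta)$ maps this set diffeomorphically onto $[0,\eps)\times\R$. If the boundary curve is closed, the deck transformation translates~$\vartheta$. In either case we obtain a cone, and different boundary curves give disjoint cones.

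It remains to see that completion adds only the tips. The function $z$ is $h$-Lipschitz, and $h\ge4z^2ds^2$. Thus a Cauchy sequence converges in the interior unless $z\to0$. In that case it eventually stays in one cone and converges to its tip. Finally, $u=2z$ is $1$-Lipschitz and vanishes at the vertices, and $u\le2a$ by Lemma~\ref{le:za}.
\end{proof}

\section{The height equation}\label{se:height}

The difference of two solutions of~\eqref{eq:height} satisfies a linear elliptic equation without zeroth-order term, so the strong maximum principle applies to it.

\subsection{Compact domains}

The next proof uses the $P$-function method of Payne and Philippin~\cite{pp}.

\begin{lemma}\label{le:dirichlet}
Let $\Omega$ be a compact connected spherical surface with smooth nonempty boundary. Then \eqref{eq:height} has a smooth solution on $\Omega$ with zero boundary values. In the interior, $0<u\le2a$.
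\end{lemma}

\begin{proof}
Replace the right side of \eqref{eq:height} by $-t$, for $t\in[0,1]$. For $t=0$ we have the solution $u=0$. The set of $t$ for which a solution exists is open, by the implicit function theorem. To see that it is closed in $(0,1]$, it suffices to bound $a$ from below \cite[Ch.~13]{gt}. For $t>0$ the solution is positive inside, with positive inward derivative~$u_n$ on the boundary.

The graph of $u$ in the Lorentzian product $\Omega\times\R$ has metric $h-du^2$. Its second fundamental form $\bar A$ has trace~$t$. With $\Theta=1/a$, and bars referring to this metric, the standard identities (compare~\cite{bar}) are
\begin{gather*}
|\bar\nabla u|^2=\Theta^2-1,\qquad \bar\nabla\Theta=-\bar A\bar\nabla u,\\
\bar\Delta u=-t\Theta,\qquad
\bar\Delta\Theta=\big(|\bar A|^2+\Theta^2-1\big)\Theta .
\end{gather*}
Choose an orthonormal frame with $\bar\nabla u$ a multiple of~$e_1$, and write $\bar Ae_1=\alpha e_1+\beta e_2$. Then $|\bar A|^2=\alpha^2+2\beta^2+(t-\alpha)^2$, and substitution gives
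$$\bar\Delta\big(a-\tfrac t2u\big)
=-a\Big[2\big(a\alpha-\tfrac t2\Theta\big)^2+2a^2\beta^2+(1-t^2)(\Theta^2-1)\Big]\le0 .$$
So $a-tu/2$ attains its minimum at a boundary point.

Let $\kappa$ be the geodesic curvature of $\partial\Omega$ with respect to the inward normal. On $\partial\Omega$ the equation reads $u_{nn}=-ta^3+\kappa u_na^2$, while $a_n=-u_nu_{nn}/a$. At the minimum point,
$$0\le\big(a-\tfrac t2u\big)_n=u_n\big(ta^2-\kappa u_na-\tfrac t2\big).$$
Since $0<u_n<1$, at that point either $a\ge\frac12$ or $a\max|\kappa|\ge t/4$. This bounds $a-tu/2$ from below by a positive constant, locally uniformly in $t\in(0,1]$. Both claims follow.
\end{proof}

\subsection{Existence and uniqueness}

Let $x$ be a point of a cone metric. The exponential map at $x$ is defined on the ball of radius $d(x)$, and some radius of this ball ends at a vertex. We have $d(x)\le\pi$, since otherwise $D$ would be covered by~$\Sp^2$. So we obtain a local isometry from the spherical cap of radius $d(x)$ into~$D$.

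Pull a positive solution back to this cap, and compare it with the solution of Lemma~\ref{le:dirichlet} on a smaller cap. This gives universal constants $c(\delta)>0$ with
\begin{equation}\label{eq:lower}
u\ge c(\delta)\quad\text{wherever } d\ge\delta .
\end{equation}
For tame solutions it follows that $a\ge c(\delta)/2$ there. Thus tame solutions satisfy uniform estimates of all orders away from the vertices.

\begin{theorem}\label{th:tame}
Every cone metric carries exactly one tame solution.
\end{theorem}

\begin{proof}
Exhaust $D$ by smooth compact domains~$\Omega_j$, and let $u_j$ be the solutions from Lemma~\ref{le:dirichlet}. They increase with~$j$, by the maximum principle. They satisfy $u_j\le2a_j$, and also $u_j\le d$, because every path to a vertex meets~$\partial\Omega_j$. On each compact set, $a_j\ge u_j/2$ is eventually bounded below. Hence $u_j$ converges smoothly to a tame solution.

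Suppose $u$ and $u'$ are tame and $\mu=\sup(u-u')>0$. Along a maximizing sequence $x_j$ we have $d(x_j)\ge\mu/2$. Pull both functions back to the caps of radius~$d(x_j)$ and pass to a limit. We obtain two solutions on a cap, Lipschitz up to its boundary, which vanish at a common boundary point. Their difference attains its maximum $\mu$ at the center, so it is constant. This is a contradiction.
\end{proof}

\begin{lemma}\label{le:vertex}
There are $r_0,C>0$, depending only on the separation constant~$\eps$, such that the tame solution satisfies
$$r/2\le r-Cr^3\le u\le r$$
at distance $r\le r_0$ from a vertex.
\end{lemma}

\begin{proof}
Let $r_1=\min\{c(\eps/2),\eps/2\}$. Define $\psi(r)$ by $\psi(0)=0$ and
$$\frac{\psi'}{\sqrt{1-\psi'^2}}=\frac{\cos r-\cos r_1}{\sin r}.$$
Then $\psi$ solves \eqref{eq:height} on every cone. It satisfies $\psi\le r_1$ and $\psi=r-O(r^3)$. By~\eqref{eq:lower}, $\psi\le u$ where $r=\eps/2$.

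Suppose $\psi-u$ has a positive supremum on $\{r\le\eps/2\}$. Lift to the cone of infinite angle, translate a maximizing sequence to $\vartheta=0$, and pass to a limit. We find an interior maximum, so the limiting difference is a positive constant. But it tends to zero with~$r$. Hence $\psi\le u$.
\end{proof}

\section{Inverting the classifying map}\label{se:inverse}

Fix an $\eps$-separated cone metric $D$ with tame solution~$u$. Put $z=u/2$, and define $ds^2$ by~\eqref{eq:dual}. Constants in this section depend only on~$\eps$.

\subsection{The interior}

On the universal cover of $D$, consider $\omega=*_hdu/(2a)$. By the height equation, $d\omega$ is $-\frac12$ times the area form. For a suitable orientation, the developing map therefore has a lift $\tilde f$ to $\Sp^3$ with $\tilde f^*\sigma=\omega$. Its induced metric is $h/4+\omega^2=ds^2$. In this metric $*\omega=-dz$, so $\omega$ is coclosed.

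Now $\omega$ is dual to the tangential part of the Killing field $q\bk$. The divergence of that tangential part is twice the mean curvature times the normal component, and the normal component is $\pm a\ne0$. So $\tilde f$ is minimal.

Its cousin $f$ is a CMC immersion. By~\eqref{eq:cousin}, after a rigid motion its height is~$z$. Since $\Delta z=-2a$, its normal satisfies $\langle\nu,\bk\rangle=-a$. The horizontal part of $f$ is a local isometry for $h_0=ds^2-dz^2$. Hence $h_0$ is flat, and $f$ is equivariant under its holonomy.

\subsection{The boundary}

\begin{lemma}\label{le:curv}
There is $C$ such that $a\le Cz$ and $|A|\le C$ on~$D$.
\end{lemma}

\begin{proof}
The sets $\{z\ge\delta\}$ are complete for $h$, hence for $ds^2\ge h/4$. Also $|\nabla z|\le1$. So the $ds^2$-distance from $x$ to the completion boundary is at least $z(x)$, and \eqref{eq:stable} gives $|A|\le C/z$. Harnack's inequality and the interior gradient estimate, applied to the positive Jacobi field $a$ on balls of radius comparable to~$z$, yield
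\begin{equation}\label{eq:harnack}
|\nabla a|\le Ca/z .
\end{equation}

By \eqref{eq:lower}, it suffices to prove $a\le Cz$ at a point $x$ at distance $r\le r_0$ from a vertex. Let $B$ be the $ds^2$-ball of radius $z(x)/2$ about~$x$. On $B$ we have $a\ge a(x)/C$, by~\eqref{eq:harnack}. The radial segment from $x$ to the vertex must leave~$B$, and its $ds^2$-length element is $\sqrt{1-u_r^2}\,dr/(2a)$. Use the Cauchy--Schwarz inequality, the bound $1-u_r^2\le2(1-u_r)$, and Lemma~\ref{le:vertex}:
$$\frac{z(x)}2\le\frac{C}{a(x)}\int_0^r\!\sqrt{1-u_r^2}
\le\frac{C}{a(x)}\sqrt{2r\,\big(r-u(x)\big)}\le\frac{C'r^2}{a(x)} .$$
As $z(x)\ge r/4$, this gives $a\le Cz$.

Now \eqref{eq:harnack} bounds $A\nabla z=\nabla a$. Where $a\le\frac12$, the vector $\nabla z$ has length at least $\frac12$, and $A$ has trace~$2$, so all of $A$ is bounded. Where $a\ge\frac12$, the height is bounded below, and we use $|A|\le C/z$.
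\end{proof}

\begin{proposition}\label{pr:inverse}
The completion of $(D,ds^2)$, with the immersion~$f$, is a half~$N$ with $\Phi(N)=D$.
\end{proposition}

\begin{proof}
Choose $\eta>0$ so small that $a\le\frac12$ on $\{z\le\eta\}$. The gradient flow of $z$ identifies this set with $\{z=\eta\}\times(0,\eta]$. Let $s$ be arclength on $\{z=\eta\}$. In the coordinates $(s,z)$,
$$f_z=e_1/\sqrt{1-a^2},\qquad f_s=b\,e_2 ,$$
where $e_1=\nabla z/|\nabla z|$ and $e_2=\pm Je_1$. By Lemma~\ref{le:curv} and~\eqref{eq:id}, the $z$-derivatives of $\log b$ and of the frame $(e_1,e_2,\nu)$ are bounded. So $f$ extends to a $C^1$ immersion on $\{z=\eta\}\times[0,\eta]$. Along $z=0$ we have $a=0$ and $f_z=\bk$.

Reflection in $P$ then gives a $C^1$ surface which is CMC off a curve. Locally it is a graph over a vertical plane which solves the CMC equation weakly, so it is smooth. On the collar, $ds^2$ is uniformly equivalent to a product metric, and $\{z\ge\eta\}$ is complete. Thus we have obtained a half. Formula~\eqref{eq:h} returns the metric $h$ by construction.
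\end{proof}

\begin{proof}[Proof of the Main Theorem, except for \rm(iii)]
Proposition~\ref{pr:inverse} shows that $\Phi$ is surjective. By Proposition~\ref{pr:forward} and Theorem~\ref{th:tame}, the metric $\Phi(N)$ determines~$z$. It therefore determines $ds^2$ and $h_0$, and hence $f$ up to congruence. This proves bijectivity and~(i).

If $D$ is a disk, then $\rho_D=1$ and the double has genus zero. Conversely, suppose the double has genus zero, and let $\gamma$ be a simple closed curve in the interior of~$N$. It separates~$N$. One of its sides has no boundary points, since otherwise the double of a suitable arc would cross $\gamma$ exactly once. That side is compact, because the distance to $\partial N$ is bounded. So it is a disk, and $N$ is simply connected. This proves~(ii).
\end{proof}

\subsection{Continuity}

We say that pointed cone metrics $D_j$ \emph{converge} to $D$ if they are $\eps$-separated for a common~$\eps$, and there are pointed embeddings $\iota_j$ of an exhaustion of $D$ into $D_j$ such that $\iota_j^*h_j\to h$ smoothly and $d_j\circ\iota_j\to d$. Pointed halves \emph{converge} if their curvatures are uniformly bounded and, along such embeddings, their metrics and heights converge smoothly up to the boundary.

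\begin{proposition}\label{pr:cont}
If $\Phi(N_j)\to\Phi(N)$, then $N_j\to N$.
\end{proposition}

\begin{proof}
By the uniform estimates, $u_j\circ\iota_j$ subconverges smoothly to a tame solution on $\Phi(N)$. By uniqueness the limit is~$u$. This gives convergence in the interior. The curvatures are uniformly bounded by Lemma~\ref{le:curv}. So in the collar coordinates $(s,z)$ all derivatives are uniformly bounded, and the convergence extends to $z=0$.
\end{proof}

\section{Surfaces of finite topology}\label{se:finite}

A \emph{slit sphere} of \emph{slit length} $n\in(0,\pi]$ is $\Sp^2$ cut open along a geodesic arc of length~$n$. Gluing copies along their edges in a one-sided or two-sided infinite chain gives a \emph{ray} or a \emph{line} of spheres. We use two facts about these metrics.
\begin{itemize}
\item The half of the unduloid of necksize $n$ corresponds under $\Phi$ to the line of spheres of slit length~$n$, with one slit sphere for each period \cite[Lem.~1.5 and \S3]{gks1}.
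\item A spherical disk whose completion boundary is a single geodesic arc of length at most $\pi$ is a ray of spheres \cite[\S2.1]{gks2}.
\end{itemize}

We also use the balancing formula of~\cite{kks}. A closed curve on a CMC surface carries a \emph{force} and a \emph{torque} which depend only on its homology class. For the double of an arc that joins two boundary points of a half, the force is horizontal. If it is nonzero, force and torque determine a \emph{line of action} in~$P$. On an unduloid this line is the axis. We call $2\pi$ times the length of the force the \emph{weight}; for necksize $n$ it equals
$$w(n):=n(2\pi-n).$$

\begin{definition}
The space $\D_{g,k}$ consists of the cone metrics of Euler characteristic $1-g$ which are cut by $k$ geodesic arcs between vertices into $k$ labelled rays of spheres and a \emph{core} with compact completion. Metrics are identified under label-preserving isometries. Convergence is as in Section~\ref{se:inverse}, with embeddings that extend to label-preserving diffeomorphisms.
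\end{definition}

\begin{lemma}\label{le:cross}
Suppose compact pieces of halves $N_j$ converge smoothly to the piece of a half that corresponds to a chain of three slit spheres. Then for large~$j$ the piece of $N_j$ is crossed by an $h_j$-geodesic of length at most~$\pi$ joining its two boundary curves. For slit length less than~$\pi$, these geodesics can be chosen to converge to a given interior slit.
\end{lemma}

\begin{proof}
The two boundary curves develop to points $q_j,q_j'$, which converge to the ends of the slit. Minimizing arcs from $q_j$ to $q_j'$ subconverge to a minimizing arc, and this arc lifts to the closure of the middle slit sphere. The developing maps converge and are local diffeomorphisms. This holds up to the boundary when they are written in the polar coordinates of Proposition~\ref{pr:forward}. So the nearby arcs also lift. For slit length less than~$\pi$ the minimizing arc is unique.
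\end{proof}

\begin{proof}[Proof of the Main Theorem \rm(iii)]
Let $M\in\M'_{g,k}$. Each end is asymptotic to an unduloid, so Lemma~\ref{le:cross} provides a geodesic across it. The part of $\Phi(M)$ beyond this geodesic is a disk with no other completion boundary, hence a ray of spheres. Its slit length is the distance between the points to which the two boundary curves develop. Moving out along the end, we see that this is the necksize. The half has Euler characteristic $1-g$, so $\Phi(M)\in\D_{g,k}$.

Conversely, let $D\in\D_{g,k}$ with $\rho_D=1$, and let $M$ be the double of $N=\Phi^{-1}(D)$. It has genus $g$ and $k$ ends. By Proposition~\ref{pr:cont}, long pieces far out in an end are smoothly close to unduloids whose necksize is the slit length. All these pieces carry the same force and torque, so their axes converge to one line. Thus the end is a radial graph about that line, and it is properly embedded. Moreover $M$ bounds the solid $\{(x,t):x\in N,\ |t|\le z(x)\}$, immersed in the obvious way. So $M\in\M'_{g,k}$.

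Proposition~\ref{pr:cont} shows that $\Phi^{-1}$ is continuous. If $M_j\to M$, then the forces and torques of the ends converge, and so do the mirror planes. By Lemma~\ref{le:cross}, after passing to a subsequence, cores of $\Phi(M_j)$ converge to a core of~$\Phi(M)$. Since the topological type is fixed, what remains are $k$ rays of spheres, and their slit lengths converge. Thus the metrics are uniformly separated, and $\Phi(M_j)\to\Phi(M)$.
\end{proof}

\section{Singular points of the moduli space}\label{se:sing}

Triunduloids, the surfaces in $\M_{0,3}$, are classified by triples of points in $\Sp^2$ up to rotation~\cite{gks1}. A triple and its mirror image have the same side lengths, so the map to necksizes has a fold along the collinear triples. We construct symmetric networks of triunduloids in which two mirror-image nodes reach this fold together. They can leave it on the same sheet or on opposite sheets, and the two families cross.

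We need the following known results. Call a Jacobi field \emph{tempered} if it grows subexponentially, and \emph{even} if it is invariant under reflection in~$P$.

\begin{theorem}[\cite{kmp,kus,gkkrs}]\label{th:known}\leavevmode
\begin{enumerate}
\item[(a)] On a noncylindrical unduloid, the tempered Jacobi fields are spanned by the Killing fields and the variation of necksize.
\item[(b)] Triunduloids are nondegenerate, and the map to triples is an analytic diffeomorphism. The tangent space of $\M_{0,3}$ consists of the even tempered Jacobi fields modulo Killing fields.
\item[(c)] Near a nondegenerate surface, $\M_{g,k}$ is an analytic manifold, and the map taking a surface to its asymptotic unduloids is an analytic embedding (both taken modulo motions).
\end{enumerate}
\end{theorem}

\subsection{Networks}

Fix $k\ge4$. Let $\Gamma$ be the plane graph consisting of a cycle $X_1Y_1\cdots X_kY_k$, nodes $O_i$ outside the cycle joined to $X_i$ and~$Y_i$, and a ray leaving each~$O_i$. Its bounded faces are $k$ triangles and a central $2k$-gon. We number the five types of edge as follows:
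$$0:\ \text{rays},\qquad 1:\ O_iX_i,\qquad 2:\ O_iY_i,\qquad 3:\ X_iY_i,\qquad 4:\ Y_iX_{i+1}.$$

Our parameter is $p=(n_0,n_3,n_4,x,y)$, where $0<n_3<n_4<\pi$ and $x,y$ are small. Define $n_1$ near $n_4-n_3$ by
\begin{equation}\label{eq:cos}
\cos n_4=\cos n_1\cos n_3-\sin n_1\sin n_3\cos x ,
\end{equation}
and define $n_2$ in the same way from~$y$. Then $n_1$ is an analytic function of $(n_3,n_4,x^2)$, with positive derivative in~$x^2$. We assume that $n_0,n_1,n_2$ are the sides of a nondegenerate triangle in an open hemisphere.

Place this triangle at each~$O_i$. At each $X_i$ place a slit sphere of slit length~$n_4$, with one edge replaced by a broken geodesic with sides $n_1,n_3$ and interior angle $\pi+x$. At each $Y_i$ do the same with $n_2$ and~$y$. Note that $x$ and $-x$ give different triangles with the same side lengths. Join these triangles according to~$\Gamma$. For each ray use a ray of spheres, and for each edge of type $e\ge1$ use a chain of $m_e$ slit spheres of slit length~$n_e$, where
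$$m_1=m_2=m_4=m,\qquad m_3=\lfloor\lambda m\rfloor .$$
The constant $\lambda>0$ is chosen below.

We obtain metrics $D(p,m)\in\D_{k+1,k}$ with a cyclic symmetry of order~$k$. For $p$ in a compact set they are uniformly separated. Interchanging $x$ and $y$ gives the mirror image.

In the half $\Phi^{-1}(D(p,m))$, every edge of $\Gamma$ carries a force, whose weight $w_e^m(p)$ depends only on the type. As $m\to\infty$, the surface near a node converges to a triunduloid, by Proposition~\ref{pr:cont}. The weights of a triunduloid satisfy strict triangle inequalities, since $w$ is strictly concave and $w(n)=w(2\pi-n)$. So for large~$m$, balancing shows that the three lines of action at a node meet in one point, the \emph{center} of the node. The angles between them are determined by the triangle of weights. Their cyclic order is the same at all nodes, because $\M_{0,3}$ is connected. Let $L_e^m(p)$ be the distance between the centers at the two ends of an edge of type~$e$. The holonomy around a face of $\Gamma$ is the motion obtained by tracing a planar polygon with these lengths and angles.

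The period of an unduloid is the perimeter of Delaunay's rolling ellipse:
$$T(n)=2\int_0^{\pi/2}\sqrt{\cos^2t+\pi^{-2}w(n)\sin^2t}\;dt .$$
Thus $T'>0$ on $(0,\pi)$. As $n\to0$ we have $T\to2$ and $T'\to\infty$.

\begin{lemma}\label{le:lip}
As $m\to\infty$, the functions $w_e^m-w(n_e)$ and $L_e^m/m_e-T(n_e)$ tend to zero uniformly on compact sets of parameters. So do their Lipschitz constants.
\end{lemma}

\begin{proof}
Call the triangles and slit spheres \emph{tiles}. Let $m_j\to\infty$ and $p_j\to p$, and choose a tile $\tau_j$ in each metric. By Proposition~\ref{pr:cont}, the doubled surfaces, pointed at~$\tau_j$, subconverge to a \emph{limit model}. This is a triunduloid if $\tau_j$ stays a bounded number of tiles from a node, and an unduloid otherwise. It depends smoothly on~$p$. The weights therefore converge.

Mark the midpoint of every slit. Then $L_e^m$ is a sum of $m_e+2$ terms: the displacements along the line of action between consecutive marks, and between the extreme marks and the centers. These terms are uniformly bounded, and those far from both nodes are close to~$T(n_e)$. This proves the uniform convergence.

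For the Lipschitz constants it now suffices to consider parameters $p_j\ne p_j'$ with a common limit~$p$. For a tile~$\tau$, let $S_\tau$ be the part of the doubled surface for $p_j$ which corresponds to $\tau$ and its neighbors. Move the matching part of the surface for $p_j'$ by an element of~$G$, so that it is a normal graph over $S_\tau$ of least supremum norm~$\delta_\tau$. By the first paragraph, $\delta_j:=\sup_\tau\delta_\tau\to0$. Put
$$\eps_j:=\delta_j+|p_j'-p_j| ,$$
and pass to a subsequence along which $(p_j'-p_j)/\eps_j\to\dot p$.

No $n_e$ equals~$\pi$, so no nonzero infinitesimal motion in $G$ is tangent to a piece of a limit model. Hence the motions chosen for adjacent tiles differ by $O(\delta_j)$. If we use the motion chosen for $\tau_j$ throughout, the graph function is $O\big((1+\ell)^2\delta_j\big)$ at a distance of $\ell$ tiles. Divided by~$\eps_j$, it subconverges smoothly to a Jacobi field $\varphi$ on the limit model. This field is even and tempered.

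The points of $\Sp^2$ to which the boundary curves develop are found by integrating~\eqref{eq:cousin} along fixed paths. They are thus smooth functions of the graph function on a compact set. It follows that $\varphi$ changes the triple, or the necksize, of the limit model at the rate prescribed by~$\dot p$. By Theorem~\ref{th:known}(a),(b), the field $\varphi$ is the derivative of the limit model in the direction~$\dot p$, up to a Killing field.

Suppose $\dot p=0$, so that $\delta_j/\eps_j\to1$. Choose $\tau_j$ with $\delta_{\tau_j}\ge\delta_j/2$. Then $\varphi$ is an even Killing field, and correcting the motion by it gives $\delta_{\tau_j}=o(\eps_j)$. This is a contradiction. So $\dot p\ne0$, and $\eps_j$ is comparable to $|p_j'-p_j|$.

The weights and the terms of $L_e^m$ are also smooth $G$-invariant functions of the graph function on compact sets. Their differences, divided by~$\eps_j$, therefore converge to the corresponding derivatives on the limit model. For a weight the limit is $\partial_{\dot p}\,w(n_e)$. For the terms of $L_e^m$ the quotients are uniformly bounded, and those far from both nodes are close to $\partial_{\dot p}\,T(n_e)$. Averaging over the edge completes the proof.
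\end{proof}

\subsection{The period equations}

The weights determine the angles $\alpha_O,\alpha_X,\alpha_Y$ at the corners of a triangular face, and the exterior angles $\beta_X,\beta_Y$ of the central face. Let $\gamma_O,\gamma_X,\gamma_Y$ be the corresponding angles of the Euclidean triangle with sides $L^m_1,L^m_2,L^m_3$. Put
\begin{align*}
E_1&=\alpha_O-\gamma_O,& E_2&=\alpha_X+\alpha_Y-\gamma_X-\gamma_Y,\\
E_3&=\beta_X+\beta_Y-2\pi/k,& E_4&=\alpha_X-\alpha_Y-\gamma_X+\gamma_Y .
\end{align*}
A triangular face closes up exactly when $E_1=E_2=E_4=0$. The holonomy of the central face is the $k$th power of a motion with rotation angle $\beta_X+\beta_Y$. So when $E_3$ is small, the holonomy of $D(p,m)$ is trivial exactly when $E^m:=(E_1,\dots,E_4)$ vanishes.

Define $E^\infty$ by the same formulas, using the weights $w(n_e)$ and the lengths $T(n_1)$, $T(n_2)$, $\lambda T(n_3)$. By Lemma~\ref{le:lip}, $E^m-E^\infty$ tends to zero in the Lipschitz norm. For finite and infinite~$m$ alike, $E_4$ changes sign when $x$ and $y$ are interchanged.

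\begin{lemma}\label{le:limit}
There are $\lambda>0$ and a zero $p_0$ of $E^\infty$ with $x=y=0$ such that:
\begin{enumerate}
\item[(a)] the derivative of $(E_1^\infty,E_2^\infty,E_3^\infty)$ with respect to $(n_0,n_3,n_4)$ is invertible at~$p_0$;
\item[(b)] near $p_0$ we have $E_4^\infty=(x^2-y^2)U$ with $U$ continuous and positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=y=0$, so that $n_1=n_2$ and $n_4=n_1+n_3$. Write $\alpha=\alpha_X=\alpha_Y$, $\beta=\beta_X=\beta_Y$ and $w_e=w(n_e)$. In the triangle of weights at~$X$, the angles opposite $w_1$ and $w_3$ are $\beta$ and $\alpha-\beta$. Its semiperimeter exceeds $w_4$, $w_3$, $w_1$ by $n_1n_3$, $n_1(2\pi-n_4)$, $n_3(2\pi-n_4)$ respectively. The half-angle formula gives
$$\sin^2\frac\beta2=\frac{n_1^2}{(n_1+n_3)(2\pi-n_3)},\qquad
\sin^2\frac{\alpha-\beta}2=\frac{n_3^2}{(n_1+n_3)(2\pi-n_1)} .$$
The equation $E_3=0$ says that $\beta=\pi/k$. As $\partial\beta/\partial n_1>0$, it defines a regular curve in the $(n_1,n_3)$-plane. Along this curve $n_1$ and $\alpha$ are smooth functions of $n_3$, up to and including $n_3=0$. There $\alpha=\beta$ and $n_1=\pi(1-\cos\beta)<\pi/2$.

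On the curve, $E_2=0$ says that
$$\lambda=2\cos\alpha\;T(n_1)/T(n_3).$$
Since $T'(n_3)\to\infty$, the right side has nonzero derivative along the curve for all small $n_3>0$. We fix such an $n_3$ and define $\lambda$ by this formula.

Next, $E_1=0$ says that $w(n_0)=2w(n_1)\sin\alpha$. At $n_3=0$, using $\beta\le\pi/4$, we have
$$2w(n_1)\sin\alpha=2\pi^2\sin^3\beta<4\pi^2\cos\beta\,(1-\cos\beta)=w(2n_1).$$
So for small $n_3$ there is a solution with $n_0<2n_1<\pi$. Then $n_0,n_1,n_2$ form a nondegenerate triangle in an open hemisphere, as required. This defines~$p_0$. The functions $E_2$ and $E_3$ do not involve~$n_0$, and we have seen that they have independent differentials. Since $\partial E_1/\partial n_0\ne0$, we obtain~(a).

The function $E_4^\infty$ is analytic and antisymmetric in $(x^2,y^2)$. So it is divisible by $x^2-y^2$, and we only need the sign of the quotient at~$p_0$. By~\eqref{eq:cos}, increasing $x^2-y^2$ with $x^2+y^2$ fixed increases $n_1$ and decreases $n_2$ at equal rates. We have
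$$w_4^2=w_1^2+w_3^2+2w_1w_3\cos\alpha_X ,$$
and $\alpha<\pi/2$. Hence $\alpha_X$ has positive derivative with respect to~$w_1$, and so $\alpha_X-\alpha_Y$ has positive derivative. At the same time the side $OX$ lengthens and $OY$ shortens, so $\gamma_Y-\gamma_X$ increases. This proves~(b).
\end{proof}

\subsection{Proof of the Singularity Theorem}

Write $n=(n_0,n_3,n_4)$, and let $\Lambda$ be the derivative in Lemma~\ref{le:limit}(a). Choose a small closed ball $B$ about the value of $n$ at~$p_0$. Then choose a small square
$$Q=\{|x+y|\le s,\ |x-y|\le s\}.$$
For $(x,y)\in Q$, the map $n\mapsto n-\Lambda^{-1}(E_1,E_2,E_3)(n,x,y)$ is a contraction of $B$ into its interior. This holds for $E^\infty$, and hence for $E^m$ when $m$ is large. So the first three equations have a unique solution $n(x,y)\in B$, which is continuous in $(x,y)$. Put
$$F(x,y):=E_4^m\big(n(x,y),x,y\big).$$

Both $E_4^m$ and $E_4^\infty$ vanish where $x=y$. The Lipschitz convergence therefore gives $|E_4^m-E_4^\infty|\le o(1)\,|x-y|$. By Lemma~\ref{le:limit}(b), we can fix $m$ so large that $F$ has the sign of $x^2-y^2$ whenever $|x+y|\ge s/2$.

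Let $Z$ be the zero set of $F$ in the interior of~$Q$. It contains the diagonal $x=y$, and coincides with it where $|x+y|\ge s/2$. By the intermediate value theorem, $Z$ meets every segment of $Q$ parallel and close to the diagonal. So some points of the diagonal are limits of off-diagonal points of~$Z$. These limit points form a compact set; let $\zeta$ be the one with $x$ largest.

Near each diagonal point beyond~$\zeta$, the set $Z$ is an arc. Suppose a neighborhood of $\zeta$ in $Z$ were a cohomology manifold over a field. Its dimension would then be one, so it would be a topological curve \cite[\S V.16]{bre}. By invariance of domain the diagonal would be open in this curve, contradicting the choice of~$\zeta$. Thus
\begin{equation}\label{eq:notmfld}
Z\text{ is not a cohomology manifold near }\zeta .
\end{equation}

By the Main Theorem, each point of $Z$ gives a surface in $\M'_{k+1,k}$ with a rotational symmetry of order~$k$. Let $M$ be the surface given by~$\zeta$. The group $\Z_k$ acts on $\M_{k+1,k}$ and on $\M'_{k+1,k}$ by shifting the labels. We claim that in both spaces its fixed set near $M$ is homeomorphic to a neighborhood of $\zeta$ in~$Z$.

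Let $M'$ be a fixed point near~$M$. It has a symmetry which shifts the ends and is close to the rotation of~$M$. The $k$th power of this symmetry preserves all the labelled axes, so the symmetry is a rotation of order~$k$. The forces of the ends sum to zero, and hence they are perpendicular to the axis of rotation. So $M'$ lies in a slab and is coplanar.

By Lemma~\ref{le:cross}, the metric $\Phi(M')$ is cut by geodesics close to the slits of~$\Phi(M)$. The pieces are triangles close to those of $\Phi(M)$, chains with the same numbers of slit spheres, and rays. By symmetry, $\Phi(M')=D(p',m)$, where $p'$ depends continuously on~$M'$. Its holonomy is trivial, so $p'=(n(x,y),x,y)$ with $(x,y)\in Z$. Together with part~(iii) of the Main Theorem, this proves the claim.

If $M$ were nondegenerate, then by Theorem~\ref{th:known}(c) the space $\M_{k+1,k}$ would be a smooth manifold near~$M$, on which relabelling acts smoothly. The fixed set would be a submanifold, contradicting~\eqref{eq:notmfld}. So $M$ is degenerate.

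Finally, let $k$ be a power of a prime~$q$. By Smith theory, the fixed set of a finite $q$-group acting on a topological manifold is a cohomology manifold over~$\Z_q$ \cite[Ch.~V]{bor}. In view of~\eqref{eq:notmfld}, neither moduli space is a topological manifold near~$M$. \qed

\end{document}
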